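\documentclass{amsart}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hm}{\mathcal H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\hd}{hd}

\title{Minimal submanifolds and the sharp homological gap for Sp$(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for $n\ge7$, a torsion-free discrete subgroup of Sp$(n,1)$ without parabolic elements is either cocompact or has homological dimension at most $4n-4$. We also show that a closed minimal submanifold of codimension at most $3$ in a quaternionic hyperbolic manifold of these dimensions has volume at least a fixed multiple of the ambient volume. The numbers $4n-4$ and $3$ are optimal. The method reaches codimension $2$ for $3\le n\le6$, and codimension $4$ for Cayley hyperbolic manifolds.
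\end{abstract}
\maketitle

\section*{Introduction}

The homological dimension $\hd\Gamma$ of a group is the largest $j$ such that $H_j(\Gamma;\mathcal M)\ne0$ for some $\Gamma$-module $\mathcal M$. Building on an inequality of Kapovich \cite{Ka} and on Corlette's gap theorem for the critical exponent \cite{C1}, Connell, Farb and McReynolds found a gap in its values.

\begin{thm}[\cite{CFM}]
Let $\Gamma$ be a torsion-free discrete group of isometries of $\mathbb H^n_{\mathbb H}$, $n\ge2$, or of $\mathbb H^2_{\mathbb O}$. Assume that $\Gamma$ has no parabolic elements and is not cocompact. Then $\hd\Gamma\le4n-2$ in the first case and $\hd\Gamma\le12$ in the second.
\end{thm}

Cocompact lattices of Sp$(n-1,1)$ have dimension $4n-4$, so this theorem leaves the size of the gap undetermined. There is a related problem about volume. Fr\k{a}czyk and Lowe \cite{FL} proved that minimal submanifolds of codimension $2$ in compact Cayley hyperbolic manifolds have volume at least linear in the ambient volume. For quaternionic hyperbolic manifolds there is a waist inequality in codimension $2$, due to Bader and Sauer \cite{BS}. To our knowledge, no linear bound was known there for minimal submanifolds of codimension greater than $1$.

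We solve both problems for $\mathbb H^n_{\mathbb H}$ when $n\ge7$. Put
$$
q(X)=\begin{cases}
2,&X=\mathbb H^n_{\mathbb H},\ 3\le n\le6,\\
3,&X=\mathbb H^n_{\mathbb H},\ n\ge7,\\
4,&X=\mathbb H^2_{\mathbb O}.
\end{cases}
$$
Theorem \ref{t:volume} gives the linear volume bound in every codimension $1\le q\le q(X)$. Theorem \ref{t:hd} improves the bounds quoted above to
$$\hd\Gamma\le4n-4\quad(n\ge7),\qquad \hd\Gamma\le4n-3\quad(3\le n\le6),\qquad \hd\Gamma\le11\quad(\mathbb H^2_{\mathbb O}).$$
For $n\ge7$ both theorems are optimal. We do not determine the optimal range for $2\le n\le6$ or for the Cayley plane.

The idea comes from the work of Lam \cite{Lam} on manifolds with Spin(9) holonomy, which follows Siu \cite{Siu}, Corlette \cite{C2} and Kong, Li and Zhou \cite{KLZ}. There, integration by parts against the parallel form controls the trace of a Hessian along a single Cayley line, and this partial trace is used to sharpen the Bochner formula. We carry out these two steps with the second fundamental form of a hypersurface in place of the Hessian, and with the second variation formula in place of the Bochner formula. It turns out that a hypersurface with mean curvature below an explicit constant $h$ is unstable, as if the Ricci curvature were positive. On the other hand, a Laplacian comparison shows that some tube around a minimal submanifold of small codimension has mean curvature below $h$. Such a tube is a barrier, and it traps a stable hypersurface unless it fills a definite part of the manifold.

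\section{Hyperbolic spaces and Laplacian comparison}

Throughout, $X=\mathbb H^n_{\mathbb F}$, where either $\mathbb F=\mathbb H$ and $n\ge3$, or $\mathbb F=\mathbb O$ and $n=2$. The sectional curvature is normalized to lie in $[-4,-1]$, and $M$ is a complete connected manifold covered by $X$. We write
$$m=\dim_{\mathbb R}\mathbb F-1,\qquad k=(m+1)(n-1),\qquad N=\dim X=m+k+1.$$
Volume is denoted by $V$, perimeter by $P$, and Hausdorff measure by $\Hm^j$.

We use the following standard facts \cite{Be,BG}. Each unit vector $\nu\in T_xM$ lies in a unique $\mathbb F$-line $L$, of real dimension $m+1$. The parallel $4$-form or $8$-form restricts to a volume form on these lines, and parallel transport takes lines to lines. Put
$$D_1=L\cap\nu^\perp,\qquad D_2=L^\perp .$$
The Jacobi operator $R(\cdot,\nu)\nu$ equals $-4$ on $D_1$ and $-1$ on $D_2$. In particular $\Ric(\nu,\nu)=-(4m+k)$.

One can identify $T_xM$ isometrically with $\mathbb F\oplus\mathbb F^{n-1}$ so that $\nu=(1,0)$ and the lines near $L$ are the graphs
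\begin{equation}\label{e:lines}
\{(u,\xi u):u\in\mathbb F\},\qquad \xi\in\mathbb F^{n-1}=D_2 .
\end{equation}
Let $e_1,\dots,e_m$ be an orthonormal basis of $D_1=\operatorname{Im}\mathbb F$. The maps $J_a\xi=\xi e_a$ of $D_2$ are skew-symmetric and satisfy $J_aJ_b+J_bJ_a=-2\delta_{ab}$.

Minimality will enter only through a maximum principle. Following White \cite{Wh}, we call a closed set $K\subset M$ a \emph{$(j,\eps)$-set} if it has the following property. Whenever $f$ is smooth near $y\in K$ and $f|_K$ has a local maximum at $y$, the sum of the $j$ smallest eigenvalues of $\Hess f(y)$ is at most $\eps|\nabla f(y)|$. The next lemma is known (see \cite{Wh}), and we include its short proof.

\begin{lem}\label{l:max}
Let $\mu$ be a Radon measure on the bundle of $j$-planes $\pi\subset TM$. Suppose that
$$\Big|\int\dv_\pi Y\,d\mu\Big|\le\eps\int|Y|\,d\mu$$
for all compactly supported $C^1$ vector fields $Y$. Then the projection $K$ of $\operatorname{supp}\mu$ to $M$ is a $(j,\eps)$-set.
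\end{lem}

\begin{proof}
Suppose that the property fails for $f$ at $y$. Subtracting the fourth power of the distance to $y$, we may assume that the maximum is strict. On a small closed ball $B$ about $y$ we have $\tr_\pi\Hess f>\eps|\nabla f|$ for every $j$-plane $\pi$. For $t<f(y)$ close to $f(y)$, the set $K\cap B\cap\{f\ge t\}$ lies in the interior of $B$. Let $\chi$ be a cut-off function supported in $B$ and equal to $1$ near this set. Then $Y=\chi\,(f-t)_+^2\nabla f$ satisfies $\dv_\pi Y\ge\eps|Y|$ along $K$, with strict inequality near $y$. This contradicts the hypothesis.
\end{proof}

The following comparison is a variant of that of Heintze and Karcher \cite{HK}.

\begin{theorem}\label{t:lap}
Let $K\ne\emptyset$ be a $(j,\eps)$-set, where $j=N-q$ and $q\ge1$. Let $d$ be the distance to $K$. Then
$$\Delta d\le(q-1)\coth d+(j+3m)\tanh d+\eps$$
as distributions on $M\setminus K$.
\end{theorem}

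\begin{proof}
By lifting $K$ we may assume that $M=X$. The function $d$ is locally semiconcave off $K$. So it is twice differentiable almost everywhere, and the singular part of $\Delta d$ is nonpositive. It is therefore enough to bound $\Delta\varphi(x)$ when $\varphi$ is smooth, $\varphi\le d$ near $x$, and $\varphi(x)=d(x)=r>0$.

Let $\gamma:[0,r]\to X$ be the geodesic from a nearest point $y\in K$ to $x$. Let $d_y$ be the distance to $y$. Since $\varphi\le d_y$ with equality at $x$, we have $\nabla\varphi=\gamma'$ and $\Hess\varphi\le\Hess d_y$ at $x$. Subtracting from $\varphi$ an arbitrarily small multiple of the squared distance to $x$, we may assume that this last inequality is strict. Let $A_r$ be the shape operator at $x$ of the hypersurface $S=\{\varphi=r\}$. Then
$$\Delta\varphi(x)\le\tr A_r,\qquad A_r<\kappa\coth\kappa r,$$
where $\kappa$ is the parallel endomorphism of $\gamma'^\perp$ equal to $2$ on $D_1$ and to $1$ on $D_2$.

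The Jacobi tensor of $S$ along $\gamma$ is
$$\kappa^{-1}\sinh\kappa(r-t)\,\big(\kappa\coth\kappa(r-t)-A_r\big),$$
which is invertible for $0\le t<r$. Hence the normal exponential map of $S$ defines a smooth function $\rho$ near $\gamma$, with $|\nabla\rho|=1$, $\rho=r$ on $S$ and $\rho(\gamma(t))=t$. A point $y'$ near $y$ is within distance $r-\rho(y')$ of $S$, and $S\subset\{d\ge r\}$. Thus $\rho\le0$ on $K$ near $y$.

Let $A_t$ be the restriction of $\Hess\rho$ to $\gamma'(t)^\perp$. Apply the definition of a $(j,\eps)$-set to $e^{\Lambda\rho}$ with $\Lambda$ large. It shows that the $j$ smallest eigenvalues of $A_0$ have sum at most $\eps$.

Take an orthonormal eigenbasis $E_1,\dots,E_{N-1}$ of $A_0$, in increasing order of eigenvalues, and transport it along $\gamma$. Put $a_i=\la A_tE_i,E_i\ra$. Let $\theta_i$ be the squared length of the $D_1$-component of $E_i$, so that $\sum\theta_i=m$. The Riccati equation $A'+A^2=\kappa^2$ gives $a_i'+a_i^2\le1+3\theta_i$. Hence, for any smooth function $u(t)$,
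$$(u^2a_i)'\le u'^2+(1+3\theta_i)u^2 .$$
We take $u=\cosh t/\cosh r$ for $i\le j$, and $u=\sinh t/\sinh r$ for $i>j$. In both cases
$$\int_0^ru^2\le\frac{r+\sinh r\cosh r}{2\cosh^2r}\le\tanh r .$$
Integration gives
\begin{align*}
a_i(r)&\le a_i(0)\cosh^{-2}r+(1+3\theta_i)\tanh r&&(i\le j),\\
a_i(r)&\le\coth r+3\theta_i\tanh r&&(i>j).
\end{align*}
There are $q-1$ indices $i>j$. Summing over $i$ proves the theorem.
\end{proof}

\section{A divergence formula for hypersurfaces}

Define positive constants $\sigma$ and $h$ by
$$\sigma=\frac{mk-4m-4}{4(m+1)(m+k)},\qquad \sigma h^2=mk-4m-k .$$
For $\mathbb H^2_{\mathbb O}$ they are $\sigma=1/20$ and $h=20$. For $\mathbb H^n_{\mathbb H}$ they are
$$\sigma=\frac{3n-7}{4(4n-1)},\qquad h^2=\frac{16(4n-1)(2n-5)}{3n-7}.$$
In all cases $\sigma<1$.

Let $\Sigma\subset M$ be a smooth hypersurface, not necessarily complete. Let $\nu$ be a unit normal, $A=\nabla\nu$ the shape operator and $H=\tr A$ the mean curvature. Then $T\Sigma=D_1\oplus D_2$. We use indices $a,b$ for an orthonormal frame of $D_1$, and $\alpha,\beta$ for one of $D_2$. Let $S$ and $T$ be the diagonal blocks of $A$ on $D_1$ and $D_2$, and let $z_a$ be the $D_2$-component of $Ae_a$. Put
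$$H_1=\tr S,\qquad H_2=\tr T,\qquad Z=\sum_a|z_a|^2,\qquad z=\sum_aJ_az_a .$$
The partial trace $H_1$ takes the place of the trace of the Hessian along a Cayley line in \cite{Lam}.

\begin{prop}\label{p:div}
The field $z$ is a globally defined smooth vector field on $\Sigma$, and
$$\dv_\Sigma z=-mk+H_1H_2+Z-2|z|^2+\tau,\qquad\text{where }\ \tau=\sum_a\tr(J_aTJ_aT).$$
\end{prop}

\begin{proof}
Put $\omega_{a\alpha}(Y)=\la\nabla_Ye_a,e_\alpha\ra$. The mean curvature vectors of $D_1$ and $D_2$ in $\Sigma$ are
$$W_1=\sum\omega_{a\alpha}(e_a)e_\alpha,\qquad W_2=-\sum\omega_{a\alpha}(e_\alpha)e_a .$$
Walczak's formula \cite{Wa} holds for two complementary orthogonal distributions on any Riemannian manifold. On $\Sigma$, with sectional curvature $K_\Sigma$, it reads
\begin{multline}\label{e:walczak}
\dv_\Sigma(W_1+W_2)+|W_1|^2+|W_2|^2\\
=\sum K_\Sigma(e_a,e_\alpha)+\sum\omega_{a\alpha}(e_b)\omega_{b\alpha}(e_a)+\sum\omega_{a\alpha}(e_\beta)\omega_{a\beta}(e_\alpha).
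\end{multline}

The holonomy determines $\omega_{a\alpha}$ in terms of $A$. Take a curve in $\Sigma$ with initial velocity $Y$, and transport $\nu$ and $e_a$ back to its initial point by the connection of $M$. At each time the two vectors lie in a common line. This line is a graph \eqref{e:lines} with $\xi(0)=0$, and $\xi'(0)$ is the $D_2$-component $(AY)_2$ of $AY$. It follows that
$$\omega_{a\alpha}(Y)=\la J_a(AY)_2,e_\alpha\ra .$$
Thus $W_1=z$, which proves the first assertion. Also $W_2=-\sum\tr(J_aT)e_a=0$, because $J_a$ is skew-symmetric and $T$ is symmetric.

The line through $e_a$ is $L$, so the plane $e_a\wedge e_\alpha$ has curvature $-1$ in $M$. By the Gauss equation, the first sum in \eqref{e:walczak} is $-mk+H_1H_2-Z$. The second sum is $\sum\la J_az_b,J_bz_a\ra$. For $a\ne b$, anticommutation gives $\la J_az_b,J_bz_a\ra=-\la J_bz_b,J_az_a\ra$. So the second sum equals $2Z-|z|^2$. The third sum is $\tau$. Substituting these values proves the formula.
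\end{proof}

The next estimate is our substitute for the refined Bochner inequality.

\begin{theorem}\label{t:key}
For every compactly supported Lipschitz function $f$ on $\Sigma$,
$$\int_\Sigma\big(|A|^2+\Ric(\nu,\nu)\big)f^2+\frac12\int_\Sigma|\nabla f|^2\ \ge\ \sigma\int_\Sigma(h^2-H^2)f^2 .$$
\end{theorem}

\begin{proof}
At a given point choose $e_\alpha$ with $Te_\alpha=\lambda_\alpha e_\alpha$. Let $\Pi_\alpha$ be the orthogonal projection of $D_2$ onto the span of $e_\alpha,J_1e_\alpha,\dots,J_me_\alpha$. In the quaternionic case $\Pi_\alpha$ commutes with every $J_a$, and in the Cayley case it is the identity. In both cases $\tr(\Pi_\alpha\Pi_\beta)=(m+1)|\Pi_\alpha e_\beta|^2$. Therefore
\begin{align*}
|T|^2-\tau&=\sum_{\alpha,\beta}\lambda_\alpha\lambda_\beta\Big(\delta_{\alpha\beta}+\sum_a\la J_ae_\alpha,e_\beta\ra^2\Big)\\
&=\frac1{m+1}\Big|\sum_\alpha\lambda_\alpha\Pi_\alpha\Big|^2\ \ge\ \frac{m+1}{k}H_2^2 .
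\end{align*}
The last step is Schwarz's inequality for the trace. We also have $|A|^2=|S|^2+2Z+|T|^2$ and $|S|^2\ge H_1^2/m$. Proposition \ref{p:div} now gives
\begin{align*}
|A|^2+\Ric(\nu,\nu)-\dv_\Sigma z-2|z|^2
&=\sigma h^2+|S|^2+|T|^2-\tau-H_1H_2+Z\\
&\ge\sigma h^2+\frac{H_1^2}{m}+\frac{m+1}{k}H_2^2-H_1H_2\\
&\ge\sigma h^2-\sigma(H_1+H_2)^2 .
\end{align*}
The difference between the last two lines is a perfect square, since
$$\Big(\frac1m+\sigma\Big)\Big(\frac{m+1}k+\sigma\Big)=\Big(\frac12-\sigma\Big)^2 .$$
To finish, multiply by $f^2$, integrate, and use
$$\int_\Sigma(\dv_\Sigma z+2|z|^2)f^2=\int_\Sigma\big(2f^2|z|^2-2f\la z,\nabla f\ra\big)\ge-\frac12\int_\Sigma|\nabla f|^2 .$$
\end{proof}

\section{Stable boundaries}

We apply Theorem \ref{t:key} to minimizers of prescribed mean curvature functionals, that is, to Gromov's $\mu$-bubbles \cite{Gr}. By an \emph{$\eta$-weight} we mean a smooth integrable function $w:M\to[0,1]$ with $|\nabla w|\le\eta$. If $V(M)<\infty$ we always take $w=1$. Otherwise we take $w$ with compact support. For any $\eta>0$ it can then be chosen equal to $1$ on any given compact set. The weighted volume $V_w(\Omega)=\int_\Omega w$ is continuous under $L^1_{\rm loc}$ convergence of sets.

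Let $\Phi$ be a smooth concave function on $(0,\infty)$, and let
$$F(\Omega)=P(\Omega)-\Phi(V_w(\Omega)).$$
We call $\Omega$ a \emph{local minimizer} if it minimizes $F$ under all modifications of sufficiently small volume that are compactly supported in a fixed neighborhood of $\partial\Omega$.

\begin{lem}\label{l:stable}
Let $\Omega$ be a local minimizer with $0<P(\Omega)<\infty$ and $V_w(\Omega)>0$. Then, with the derivatives of $\Phi$ evaluated at $V_w(\Omega)$,
$$\sigma(h^2-\Phi'^2)\le\eta|\Phi'|+|\Phi''|\,P(\Omega).$$
\end{lem}

\begin{proof}
In small balls, $\Omega$ minimizes perimeter up to an error bounded by a constant times the volume changed. The regularity theory for such sets applies \cite{Ma,Mo}. The boundary consists of a hypersurface $\Sigma$ and a closed singular set of dimension at most $N-8$, and its area in balls of small radius $s$ is locally $O(s^{N-1})$. The first variation gives $H=\Phi'w$, so $\Sigma$ is smooth and $H^2\le\Phi'^2$. For $f$ compactly supported in $\Sigma$, the second variation gives
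$$0\le\int_\Sigma\Big(|\nabla f|^2-\big(|A|^2+\Ric(\nu,\nu)+\Phi'\partial_\nu w\big)f^2\Big)-\Phi''\Big(\int_\Sigma wf\Big)^2 .$$
For $f\ge0$, Theorem \ref{t:key} then yields
$$\big(\sigma(h^2-\Phi'^2)-\eta|\Phi'|\big)\int_\Sigma f^2\le\frac32\int_\Sigma|\nabla f|^2+|\Phi''|\Big(\int_\Sigma f\Big)^2 .$$

Since $\Sigma$ has finite area, it has cut-off functions at infinity of arbitrarily small Dirichlet integral. Any compact part of the singular set can be covered by finitely many balls of radii $s_i$ with $\sum s_i^{N-3}$ arbitrarily small. So it too can be cut off at arbitrarily small cost. Thus there are admissible functions $0\le f_i\le1$ with $f_i\to1$ almost everywhere and $\int_\Sigma|\nabla f_i|^2\to0$. We pass to the limit and divide by $P(\Omega)$.
\end{proof}

We need one auxiliary isoperimetric estimate. Its proof is a variational form of the method of Bavard and Pansu \cite{BP}.

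\begin{prop}\label{p:iso}
Every measurable set $\Omega\subset M$ of finite volume satisfies
$$P(\Omega)\ge h\,V(\Omega)\Big(1-\Big(\frac{V(\Omega)}{V(M)}\Big)^\sigma\Big),$$
where the quotient is $0$ if $V(M)=\infty$.
\end{prop}

\begin{proof}
Suppose that $\Omega_0$ violates the inequality. Put
$$\Phi(s)=h_1s\big(1-(s/v)^\sigma\big).$$
Here $v=V(M)$ if this is finite, and $v$ is a large number otherwise. We can choose $v$ and $h_1<h$ so that $P(\Omega_0)<\Phi(V(\Omega_0))$. Fix $\eta>0$ with $\eta h_1<\sigma(h^2-h_1^2)$. Choose an $\eta$-weight with $\int_Mw\ge v$ and $F(\Omega_0)<0$.

Since $\Phi$ is bounded above, a minimizing sequence for $F$ has bounded perimeter. By compactness and lower semicontinuity, $F$ has a minimizer $\Omega$. From $F(\Omega)<0$ we get
$$0<V_w(\Omega)<v,\qquad P(\Omega)<\Phi(V_w(\Omega)).$$
Neither $\Omega$ nor its complement is a null set, so $P(\Omega)>0$.

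Put $x=(V_w(\Omega)/v)^\sigma\in(0,1)$. Then $\Phi'=h_1(1-(1+\sigma)x)$, so $|\Phi'|\le h_1$. Moreover
\begin{align*}
|\Phi''|\,\Phi&=h_1^2\sigma(1+\sigma)x(1-x)\\
&\le h_1^2\sigma(1+\sigma)x\big(2-(1+\sigma)x\big)=\sigma(h_1^2-\Phi'^2).
\end{align*}
Lemma \ref{l:stable} gives $\sigma(h^2-h_1^2)\le\eta h_1$, contrary to the choice of $\eta$.
\end{proof}

\section{A linear volume bound}

The infimum over $r>0$ of $(q-1)\coth r+(N-q+3m)\tanh r$ is less than $h$ for $1\le q\le q(X)$. Indeed, in this range the infimum equals $2\sqrt{(q-1)(N-q+3m)}$, and
\begin{equation}\label{e:num}
4(q-1)(N-q+3m)<h^2 .
\end{equation}
To check \eqref{e:num}, note that it is trivial for $q=1$. For the Cayley plane and $q\le4$, the left side is at most $396$, while $h^2=400$. In the quaternionic case with $q=2$, it is equivalent to $20n^2-81n+69>0$, which holds for $n\ge3$. With $q=3$ it is equivalent to $(2n-13)(n-2)>0$, which holds for $n\ge7$.

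\begin{theorem}\label{t:tube}
There are positive constants $\eps,R,c$, depending only on $X$, with the following property. Let $1\le q\le q(X)$, and let $K\subset M$ be a nonempty compact $(N-q,\eps)$-set. Then the $R$-neighborhood of $K$ has volume at least $c\,V(M)$. In particular $V(M)<\infty$.
\end{theorem}

\begin{proof}
Let $d$ be the distance to $K$, and let $U_r=\{d<r\}$. By Theorem \ref{t:lap} and \eqref{e:num}, there are $\eps>0$, $0<r_0<R$ and $0<h_0<h$, depending only on $X$ and $q$, such that
\begin{equation}\label{e:shell}
\Delta d\le h_0\quad\text{on }\{r_0<d<R\}.
\end{equation}
Fix $h_0<h_1<h_2<h$, and define $\theta\in(0,1)$ by $h(1-\theta^\sigma)=h_2$. We claim that, for every $r\in(r_0,R)$,
\begin{equation}\label{e:claim}
V(U_r)\ge\theta V(M)\qquad\text{or}\qquad P(U_r)\ge(h_2-h_1)\theta V(M).
\end{equation}
The coarea formula gives $\int_{r_0}^RP(U_r)\,dr\le V(U_R)$. So the claim implies the theorem, after taking the worst constants over the finitely many values of $q$.

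Suppose that \eqref{e:claim} fails for some $r$. Choose an $\eta$-weight that equals $1$ on $U_R$, with $\eta h_1<\sigma(h^2-h_1^2)$. We minimize
$$F=P-h_1V_w$$
among sets $\Omega\supset U_r$ of finite volume with $V(\Omega)\le\theta V(M)$. On this class Proposition \ref{p:iso} gives $P\ge h_2V$, and hence
$$F\ge(1-h_1/h_2)P\ge(h_2-h_1)V .$$
Thus a minimizing sequence has bounded perimeter and bounded volume, and a minimizer $\Omega$ exists. Since $F(\Omega)\le F(U_r)\le P(U_r)$, the failure of \eqref{e:claim} gives $V(\Omega)<\theta V(M)$. So the volume constraint is inactive.

We show that the obstacle is also inactive. The level sets of $d$ are null off $K$. We may therefore choose $r'\in(r,R)$ so close to $r$ that $\Omega\cup U_s$ is a competitor for all $s\in(r,r')$. Put $g=(r'-d)_+$. Let $\chi\ge0$ be smooth and supported in $\{d>r_0\}$. Testing \eqref{e:shell} with $g\chi$, and using $|\nabla d|=1$ almost everywhere off $K$, we obtain
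$$\int_M\chi|\nabla g|\le\int_Mg|\nabla\chi|+h_0\int_Mg\chi .$$
The complement $\Omega^c$ lies in $\{d\ge r\}$. So we can approximate its characteristic function by such functions $\chi$, locally in $L^1$ and with convergence of the total variation measures. This gives
\begin{equation}\label{e:cal}
\int_{\Omega^c}|\nabla g|\le\int_{\partial^*\Omega}g+h_0\int_{\Omega^c}g,
\end{equation}
where $\partial^*$ denotes the reduced boundary.

For almost every $s$,
$$P(\Omega\cup U_s)-P(\Omega)=\Hm^{N-1}(\partial^*U_s\setminus\Omega)-\Hm^{N-1}(\partial^*\Omega\cap U_s).$$
We integrate in $s$ and use minimality, the coarea formula and \eqref{e:cal}:
\begin{align*}
0\le\int_r^{r'}\big(F(\Omega\cup U_s)-F(\Omega)\big)\,ds
&=\int_{\Omega^c}|\nabla g|-\int_{\partial^*\Omega}g-h_1\int_{\Omega^c}g\\
&\le(h_0-h_1)\int_{\Omega^c}g .
\end{align*}
Hence $\Omega$ contains $U_{r'}$ up to a null set, and its boundary stays at a positive distance from $U_r$.

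Therefore $\Omega$ is a local minimizer in the sense of Section 3, with $\Phi(s)=h_1s$. Also $P(\Omega)\ge h_2V(\Omega)>0$. Lemma \ref{l:stable} gives $\sigma(h^2-h_1^2)\le\eta h_1$. This contradiction proves \eqref{e:claim}.
\end{proof}

\begin{theorem}\label{t:volume}
There is a constant $c(X)>0$ with the following property. Let $M$ be a complete connected manifold covered by $X$. Let $W$ be a closed minimal submanifold of $M$, or more generally a nonzero stationary integral varifold with compact support. If $W$ has codimension $1\le q\le q(X)$, then
$$\operatorname{mass}W\ge c(X)\,V(M).$$
\end{theorem}

\begin{proof}
Put $j=N-q$. By Lemma \ref{l:max}, the support $K$ of $W$ is a $(j,0)$-set. So $V(U_R)\ge c\,V(M)$ by Theorem \ref{t:tube}.

Let $\widetilde W$ be the lift of $W$ to $X$. Its density is at least $1$ on its support. Since $X$ is simply connected and nonpositively curved, the monotonicity formula shows that $\widetilde W$ has mass at least $\omega_j$ in each unit ball centered on its support. Here $\omega_j$ is the volume of the Euclidean unit $j$-ball. Hence $\|\widetilde W\|(B_{R+1}(\tilde x))\ge\omega_j$ whenever $\tilde x$ lies over a point $x\in U_R$. Integrating over $M$ and unfolding, we obtain
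$$\omega_jV(U_R)\le\int_M\|\widetilde W\|(B_{R+1}(\tilde x))\,dx=V(B_{R+1})\operatorname{mass}W,$$
where $B_{R+1}$ is a ball in $X$. The theorem follows.
\end{proof}

For $\mathbb H^n_{\mathbb H}$ the conclusion fails in codimension $4$. The quotient by a torsion-free cocompact lattice of Sp$(n-1,1)$ has infinite volume, and it contains a closed totally geodesic submanifold of that codimension.

\begin{cor}
Let $M$ be closed and $1\le q\le q(X)$. Every cycle representing a nonzero class in $H_{N-q}(M;\mathbb Z)$ or $H_{N-q}(M;\mathbb Z/p)$ has mass at least $c(X)V(M)$.
\end{cor}

\begin{proof}
The class contains a cycle of least mass, and the varifold associated with this cycle is nonzero, integral and stationary \cite{Fe}.
\end{proof}

\section{The homological gap}

To allow arbitrary coefficients, we minimize the measure of a set that carries a homology class. This use of minimizing sequences is standard in the study of the Plateau problem; compare \cite{DDG}. We need the following form of the Federer--Fleming projection.

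\begin{lem}\label{l:ff}
There are constants $c_1,C_1>0$, depending only on $N$, with the following property. Let a closed cube $Q\subset\mathbb R^N$ be divided dyadically into cubes of side $\ell$, and let $Q'$ be the union of those that meet $\partial Q$. Let $0<j<N$, and let $E$ be a compact set with $\Hm^j(E\cap Q)\le c_1\ell^j$. Then there is a Lipschitz map $\phi$, equal to the identity off the interior of $Q$ and taking each small cube into itself, such that
$$\Hm^j(\phi(E)\cap\operatorname{int}Q)=0,\qquad \Hm^j(\phi(E\cap Q))\le C_1\Hm^j(E\cap Q').$$
\end{lem}

\begin{proof}
By \cite[Proposition 3.1]{DS}, there is a Lipschitz map, equal to the identity off $\operatorname{int}Q$, that sends $E\cap Q$ into the union of $\partial Q$ and the $j$-skeleton. It takes each small cube into itself, and multiplies the measure of the part of $E$ in that cube by at most a dimensional constant. If $c_1$ is small, the image covers no $j$-face. In each $j$-face not contained in $\partial Q$, project the image radially to the boundary of the face from a point that it misses. Extend this to a Lipschitz map that preserves all faces and fixes $\partial Q$. The remaining measure lies in $\partial Q$, and it comes from $E\cap Q'$.
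\end{proof}

\begin{theorem}\label{t:hd}
Let $\Gamma$ be a torsion-free discrete group of isometries of $X$. Assume that $\Gamma$ has no parabolic elements and is not cocompact. Then
$$H_j(\Gamma;\mathcal M)=0\qquad\text{for all }j\ge N-q(X)\text{ and all }\Gamma\text{-modules }\mathcal M .$$
In particular, $\hd\Gamma\le4n-4$ if $X=\mathbb H^n_{\mathbb H}$ and $n\ge7$.
\end{theorem}

\begin{proof}
A lattice without parabolic elements is cocompact, so $M=\Gamma\backslash X$ has infinite volume. Being noncompact, $M$ has no homology in degrees $j\ge N$. Suppose that $0\ne\zeta\in H_j(M;\mathcal M)$, where $N-q(X)\le j<N$. We shall construct a nonempty compact $(j,\eps)$-set, with $\eps$ as in Theorem \ref{t:tube}. This will be a contradiction.

Fix a small $\delta>0$, and let $M_0=\{\operatorname{inj}\ge\delta\}$ be the thick part. Since there are no parabolic elements, the Margulis lemma gives two facts. The components of $\{\operatorname{inj}\le\delta\}$ are compact and form a locally finite family. The fundamental group of each component of $\{\operatorname{inj}<2\delta\}$ has cyclic image in $\Gamma$.

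For $x\in M_0$, let $Q_x(s)=[-s,s]^N$ in normal coordinates at $x$. Fix $s_0>0$ so that these coordinates are $2$-bi-Lipschitz on $Q_x(2s_0)$ for all $x\in M_0$.

\emph{Step 1. A minimizing sequence.}
We say that a compact set \emph{carries} $\zeta$ if $\zeta$ comes from the homology of each of its neighborhoods. This property is preserved by maps $M\to M$ homotopic to the identity. Choose a smooth proper function $\psi\ge0$ with $|\nabla\psi|\le1$. Consider
$$\mathcal A(E)=\int_Ee^{\eps\psi}\,d\Hm^j$$
on the class of compact $j$-rectifiable sets of finite measure that carry $\zeta$. This class contains the support of any smooth cycle representing $\zeta$.

Let $E_i$ be a minimizing sequence. Lift $e^{\eps\psi}\Hm^j|_{E_i}$ by the approximate tangent planes to a measure $\mu_i$ on the bundle of $j$-planes. After passing to a subsequence, $\mu_i$ converges to a finite measure $\mu$ when tested against compactly supported continuous functions. We use the same letters for the projections of these measures to $M$.

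Let $\phi_t$ be the flow of a compactly supported smooth field $Y$. Then
$$\mathcal A(\phi_tE_i)-\mathcal A(E_i)=\int\big(e^{\eps(\psi\circ\phi_t-\psi)}\operatorname{Jac}_\pi\phi_t-1\big)\,d\mu_i .$$
The integrand is continuous and has compact support, and the limit of the left side is nonnegative. So the integral against $\mu$ is nonnegative for every $t$. Differentiating at $t=0$ gives
$$\int\big(\dv_\pi Y+\eps\la\nabla\psi,Y\ra\big)\,d\mu=0 .$$
By Lemma \ref{l:max}, the support $K_0\subset M$ of $\mu$ is a $(j,\eps)$-set.

\emph{Step 2. The set $K_0$ is nonempty.}
Suppose that $\mu=0$. Since $\psi$ is proper and $\mathcal A(E_i)$ is bounded, it follows that $\Hm^j(E_i)\to0$.

Choose a uniformly separated set of points $x\in M_0$ such that the cubes $Q_x(s_0/2)$ cover $M_0$. The cubes $Q_x(s_0)$ can be split into finitely many families, each consisting of disjoint cubes. Fix a small $\ell$, and apply Lemma \ref{l:ff} to $E_i$ in these cubes, one family at a time. Each stage involves finitely many cubes, multiplies the measure by a bounded factor, and moves points by $O(\ell)$. So the hypothesis of the lemma holds at every stage if $i$ is large. After $Q_x(s_0)$ has been treated, the set is null in its interior. If $\ell$ is small, the later stages cannot move a point from outside this interior into $Q_x(s_0/2)$. We obtain a compact set $E$ that carries $\zeta$ and satisfies $\Hm^j(E\cap M_0)=0$.

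Triangulate $M$ smoothly by simplices of diameter less than $\delta$. Let $B$ be the union of the closed simplices that meet $M\setminus M_0$. Then $B\subset\{\operatorname{inj}<2\delta\}$. Project $E$ radially in the simplices of dimension at least $j$ that are not contained in $B$, in decreasing order of dimension. This is possible because the set remains $\Hm^j$-null outside $B$. Hence $\zeta$ comes from the union of $B$ and the $(j-1)$-skeleton, and therefore from $H_j(B;\mathcal M)$.

Each component of $B$ lifts to a cover of $M$ with cyclic fundamental group. Such a cover is homotopy equivalent to a circle or a point. As $j\ge2$, we get $\zeta=0$, a contradiction.

\emph{Step 3. The set $K_0\cap M_0$ is compact.}
Since $\mu$ is finite, it suffices to find $c_2>0$ such that $\mu(Q_x(s_0))\ge c_2$ for all $x\in K_0\cap M_0$.

Let $x\in M_0$, put $u(s)=\mu(Q_x(s))$, and suppose that $u(s_0)$ is small. Let $s\in[s_0/2,s_0]$ satisfy $u(s)>0$. Divide $Q=Q_x(s)$ dyadically into cubes of side $\ell$, where
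$$\Lambda u(s)^{1/j}\le\ell\le2\Lambda u(s)^{1/j}.$$
If $\Lambda$ is a large dimensional constant, then Lemma \ref{l:ff} applies to $E_i$ for all large $i$, because $e^{\eps\psi}\ge1$. The weight varies by a bounded factor on $Q$. Comparing $E_i$ with the competitor $\phi(E_i)$ therefore gives
$$\mu_i(\operatorname{int}Q)\le C\mu_i(Q')+o(1),$$
with $C$ independent of $x$ and $s$. In the limit, $u(s-2\ell)\le C\big(u(s)-u(s-2\ell)\big)$. That is,
$$u(s-2\ell)\le\frac{C}{C+1}\,u(s).$$

We iterate this inequality, starting from $s=s_0$. The values of $u$ decrease geometrically, so the total decrease of $s$ is at most a constant times $u(s_0)^{1/j}$. If $u(s_0)$ is less than a suitable constant $c_2$, this total is less than $s_0/2$. Then $u(s_0/2)=0$, and so $x\notin K_0$.

\emph{Step 4. Conclusion.}
If $K_0$ meets $M_0$, let $K$ consist of $K_0\cap M_0$ together with the parts of $K_0$ in the finitely many components of $\{\operatorname{inj}\le\delta\}$ that meet $K_0\cap M_0$. Otherwise, let $K$ be the part of $K_0$ in one component that it meets. In either case $K$ is nonempty, compact and open in $K_0$. The defining property of a $(j,\eps)$-set is local, so $K$ is a $(j,\eps)$-set. Since $V(M)=\infty$, this contradicts Theorem \ref{t:tube}.
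\end{proof}

\begin{cor}
Let $n\ge7$.
\begin{enumerate}
\item Every subgroup of infinite index in the fundamental group of a closed quaternionic hyperbolic manifold of dimension $4n$ has homological dimension at most $4n-4$.
\item The limit set of a convex cocompact subgroup of {\rm Sp}$(n,1)$ is either the whole sphere $S^{4n-1}$ or has topological dimension at most $4n-5$.
\end{enumerate}
\end{cor}

\begin{proof}
The first statement is a special case of Theorem \ref{t:hd}. For the second, pass to a torsion-free subgroup $\Gamma$ of finite index. It has a finite classifying space, so its homological and cohomological dimensions agree. By the theorem of Bestvina and Mess \cite{BM}, the limit set has dimension $\hd\Gamma-1$. Now apply Theorem \ref{t:hd}.
\end{proof}

Torsion-free cocompact lattices of Sp$(n-1,1)$ attain the bounds $4n-4$ and $4n-5$.

\end{document}
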